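\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cf}{\mathcal F}
\newcommand{\cn}{\mathcal N}
\newcommand{\cu}{\mathcal U}
\newcommand{\ca}{\mathcal A}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\off}{\text{ off }}
\newcommand{\eps}{\varepsilon}

\title[Critical clusters conditioned on their volume]{Local limits of critical percolation clusters conditioned on their volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that critical bond percolation, conditioned on the cluster of the origin having exactly $n$ vertices, converges locally to the incipient infinite cluster. This holds on $\Z^2$, on $\Z^d$ for $d\ge 11$, and for sufficiently spread-out models when $d>6$. More strongly, the local statistics of a critical cluster with $n$ vertices are close to those of the incipient infinite cluster outside an event of probability exponentially small in $n$. Hence all translation invariant conditionings of sub-exponential cost have the same limit. In the other dimensions, we reduce these statements to a uniformity property of the conditioning on a distant connection.
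\end{abstract}

\keywords{Critical percolation, incipient infinite cluster, local limit, lattice animals, large deviations}
\subjclass[2020]{60K35, 82B43, 60F10}

\maketitle

\section{Introduction}

Bernoulli bond percolation on $\Z^d$ at its critical parameter has clusters of every size but no infinite one. The latter fact is classical in the plane and in high dimension, and it was recently established in all dimensions, see \cite{openai}. An infinite critical cluster can nevertheless be produced by a limiting procedure. {\sc Kesten} \cite{kesten} showed that on $\Z^2$ the configuration, conditioned on the origin being connected to distance $n$, converges locally as $n$ grows. The limit $\nu$ is called the incipient infinite cluster (IIC) measure. {\sc J\'arai} \cite{jarai} proved that $\nu$ also describes the largest clusters and the spanning clusters of a box, seen from a typical vertex, and {\sc Basu} and {\sc Sapozhnikov} \cite{bs} extended Kesten's construction to slabs. In high dimension, the IIC was constructed by {\sc van der Hofstad} and {\sc J\'arai} \cite{hj}, see also {\sc Heydenreich}, {\sc van der Hofstad} and {\sc Hulshof} \cite{hhh}. {\sc Chatterjee}, {\sc Chinmay}, {\sc Hanson} and {\sc Sosoe} \cite{cchs} then showed that a connection to an arbitrary distant set leads to the same measure.

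\medskip
For a critical branching process, the classical way to make the tree large is to fix its number of vertices. The local limit is then the same as for the conditioning on survival, see {\sc Kennedy} \cite{kennedy} and {\sc Janson} \cite{janson}. The corresponding question for percolation is whether
\begin{equation}\label{eq:question}
\P\bigl(\,\cdot\bigm| |C|=n\bigr)\underset{n\to+\infty}{\longrightarrow}\nu,
\end{equation}
where $C$ is the cluster of the origin and $|C|$ its number of vertices. This conditioning is the one used by {\sc Hara} and {\sc Slade} \cite{hs} to study the scaling limit of critical clusters in high dimension. We are not aware of an earlier proof of \eqref{eq:question}. The event $\{|C|=n\}$ is not monotone and depends on the whole cluster, so the correlation inequalities used for connection events do not apply to it directly. Moreover, a limit theorem under $\{|C|\ge n\}$ says nothing about a prescribed value of $n$.

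\medskip
We prove \eqref{eq:question} in the following three cases:
\begin{itemize}
\item[(a)] the nearest-neighbour model with $d=2$;
\item[(b)] the nearest-neighbour model with $d\ge 11$;
\item[(c)] the spread-out model with $d>6$ and a large enough range.
\end{itemize}
It follows from a stronger statement, Theorem \ref{theo:LD}. Let $F$ be a function of finitely many edges, and let $\overline F$ be the average, over the vertices $x$ of $C$, of $F$ evaluated on the configuration seen from $x$. For every $\eps>0$ there is $c>0$ such that, for $n$ large,
\begin{equation}\label{eq:LDintro}
\P\bigl(|C|=n,\ |\overline F-\nu(F)|>\eps\bigr)\le e^{-cn}.
\end{equation}
Since $\P(|C|=n)$ decays sub-exponentially, this has the following consequences.
\begin{itemize}
\item[(i)] The convergence \eqref{eq:question} holds, even if the parameter is not critical but tends to the critical one at an arbitrary speed. See Section \ref{sec:volume}.
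\item[(ii)] Every translation invariant conditioning which forces the cluster to be large, at a cost sub-exponential in its volume, has local limit $\nu$. See Section \ref{sec:subexp}.
\item[(iii)] In a box of side $N$, all the clusters with more than a suitable multiple of $\log N$ vertices simultaneously have the statistics of the IIC. See Section \ref{sec:box}.
\item[(iv)] The free energy of lattice animals weighted by their edges and their perimeter is differentiable at the critical percolation point. See Section \ref{sec:animals}.
\end{itemize}

\medskip
Exponential estimates on clusters of a given volume were known for some special statistics. {\sc Aizenman}, {\sc Kesten} and {\sc Newman} \cite{akn} control the ratio of the perimeter to the number of open edges. {\sc Madras} \cite{madras} proved that every admissible pattern occurs with positive density, and deduced a ratio limit theorem for $\P(|C|=n)$. {\sc Bandyopadhyay}, {\sc Steif} and {\sc Tim\'ar} \cite{bst} studied the relative frequency of two patterns which can be exchanged locally. These results do not identify the frequency of a single pattern, for instance the mean degree of the cluster.

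\medskip
The main step is Theorem \ref{theo:main}. It states that if the law of the cluster is tilted by a translation invariant weight which favours large clusters, and if the ratio of the weights of two clusters that differ by a bounded amount tends to $1$, then the tilted law converges to $\nu$. For branching processes, a ratio criterion of this kind is due to {\sc Abraham} and {\sc Delmas} \cite{ad}. On a lattice, the large part of the cluster may enter a box through several pieces, which are also obstacles for the rest. We bound the number of pieces by two with the counting argument of {\sc Burton} and {\sc Keane} \cite{bk}, and we show that two pieces merge far from the origin. We then obtain \eqref{eq:LDintro} by replacing a hard constraint with a soft one, as is usual for the equivalence of ensembles, see {\sc Georgii} \cite{georgii}.

\medskip
The only input specific to (a), (b) and (c) is Assumption (A) of Section \ref{sec:distant}, which says that the conditioning on a distant connection converges uniformly in the target and in the obstacles. We do not prove (A) for the nearest-neighbour model with $3\le d\le 10$. In these dimensions our results are conditional on it.

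\medskip
Section \ref{sec:back} collects the notations and three preliminary lemmas, and checks (A) in the cases above. Section \ref{sec:main} contains the criterion for tilted measures, and Section \ref{sec:LD} the exponential estimate. The conditionings are treated in Section \ref{sec:ex} and the lattice animals in Section \ref{sec:animals}.

\section{Technical background on critical clusters}
\label{sec:back}

\subsection{First notations}

Let $d\ge2$. Two points $x,y\in\Z^d$ are joined by an edge when $x-y\in\cn$. In the nearest-neighbour model $\cn=\{x;\ \|x\|_1=1\}$ and we set $L=1$. In the spread-out model of range $L$, $\cn=\{x;\ 0<\|x\|_\infty\le L\}$. An edge \emph{touches} a set of vertices if at least one of its endpoints is in that set.

Under $\P_q$ the edges are open independently with probability $q$. We write $p\in(0,1)$ for the critical parameter and $\P=\P_p$. The cluster $C$ of the origin is viewed as a graph, made of its vertices and its open edges. We set
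\[
t_m=\P(|C|>m).
\]
We use the Harris and BK inequalities, see \cite{grimmett}, and the fact that $\E[|C|]=+\infty$, see \cite{an}.

Let $\Lambda_R=[-R,R]^d\cap\Z^d$, and let $\partial\Lambda_R$ be the set of vertices outside $\Lambda_R$ with a neighbour in $\Lambda_R$. We denote by $c_R>0$ the probability that all the edges touching $\Lambda_R$ are open. Let $\cf_s$ be the $\sigma$-field generated by the edges with both endpoints in $\Lambda_s$. A function is \emph{local} if it is $\cf_s$-measurable for some $s$. For two probability measures on configurations we set
\[
\|\mu-\mu'\|_s=\sup_{E\in\cf_s}|\mu(E)-\mu'(E)|,
\]
and $\mu_n\to\mu$ means that $\|\mu_n-\mu\|_s\to0$ for every $s$.

For sets of vertices $V,V',D$, the event $\{V\lr V'\off D\}$ holds if some open path, possibly of length zero, goes from $V$ to $V'$ without visiting $D$.

\subsection{The set of animals}

An \emph{animal} $K$ is a finite connected subgraph of the lattice. It has $|K|$ vertices and $e(K)$ edges. Its perimeter $b(K)$ is the number of edges which touch $K$ and do not belong to $K$. If $K$ contains the origin, then
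\[
\P(C=K)=w(K):=p^{e(K)}(1-p)^{b(K)}.
\]
We denote by $\rho(K,K')$ the number of vertices and edges which belong to exactly one of $K$ and $K'$. Functions of animals are extended by $0$ to infinite clusters.

Let $\theta_x$ be the translation of configurations which brings $x$ to the origin. When $C$ is finite, we set
\[
\overline F=\frac1{|C|}\sum_{x\in C}F\circ\theta_x .
\]
If $F$ is bounded and measurable, and $\psi\ge0$ is a translation invariant function of animals with $\psi(C)$ integrable, then for every parameter $q$,
\begin{equation}\label{eq:reroot}
\E_q[\psi(C)F]=\E_q[\psi(C)\overline F].
\end{equation}
Indeed, by translation invariance, the variables $\psi(C)|C|^{-1}\ind_{\{x\in C\}}F\circ\theta_x$ and $\psi(C)|C|^{-1}\ind_{\{-x\in C\}}F$ have the same expectation, and we sum over $x$.

The first lemma is due to {\sc Kunz} and {\sc Souillard} \cite{ks}. We recall its proof, which covers both models.

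\begin{lem}\label{lem:subexp}
If $C$ is a.s.\ finite, then $\lim_{n\to+\infty}n^{-1}\log\P(|C|=n)=0$.
\end{lem}

\begin{proof}
Let $a_n$ be the sum of $w(K)$ over the animals with $n$ vertices whose smallest vertex, in the lexicographic order, is the origin. Then $\P(|C|=n)=na_n$. Take two such animals $K,K'$, with $n$ and $m$ vertices, and let $x$ be the largest vertex of $K$. Translate $K'$ by $y=x+(1,0,\ldots,0)$ and add the edge $\{x,y\}$. The resulting animal has weight at least $p\,w(K)w(K')$, and its $n$ smallest vertices are those of $K$. Thus $a_{n+m}\ge p\,a_na_m$. By Fekete's lemma, $n^{-1}\log a_n$ has a limit, which is non-positive. It cannot be negative since $\E[|C|]=+\infty$.
\end{proof}

A vertex $x$ of an animal $K$ is \emph{$(R,m)$-branching} if the box $x+\Lambda_R$ is the vertex set of a connected subgraph of $K$, and if deleting this box from $K$ leaves at least three components with more than $m$ vertices. The next lemma is a form of the counting argument of \cite{bk}.

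\begin{lem}\label{lem:branch}
An animal $K$ has at most $|\Lambda_{2R}|\,|K|/m$ vertices which are $(R,m)$-branching.
\end{lem}

\begin{proof}
Take a maximal family of $(R,m)$-branching vertices with disjoint boxes, and let $j$ be its size. It is enough to prove that $j\le|K|/m$. Contract each of these $j$ boxes to a single vertex, and fix a vertex $o$ of the resulting connected graph $\Gamma$. For each contracted vertex $v$, choose two components of $\Gamma\setminus\{v\}$ which avoid $o$ and come from more than $m$ vertices of $K$.

Let $H$ and $H'$ be components chosen for distinct vertices $v$ and $v'$. If $v'\in H$, then $\Gamma\setminus H$ is connected, contains $o$ and avoids $v'$, so that $H'\subset H\setminus\{v'\}$. The case $v\in H'$ is symmetric. If $v'\notin H$ and $v\notin H'$, then $H\cup\{v\}$ lies in a component of $\Gamma\setminus\{v'\}$ other than $H'$, so that $H\cap H'=\emptyset$.

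The $2j$ chosen sets therefore form a forest under inclusion. Moreover, a set which strictly contains one of the two sets chosen for $v'$ contains $v'$, and hence both of them. Thus every node which is not a leaf has at least two children, and there are at least $j$ leaves. The leaves are disjoint and each accounts for more than $m$ vertices of $K$.
\end{proof}

\subsection{Conditioning on a distant connection}
\label{sec:distant}

A pair $(V,D)$ of finite sets of vertices is \emph{$R$-admissible} if both sets are disjoint from $\Lambda_R$, and if $V$ is non-empty and contained in the connected component of the origin in the lattice deprived of $D$. We shall work under the following assumption.

\medskip
\noindent\textbf{(A)} \emph{The cluster $C$ is a.s.\ finite, and there is a probability measure $\nu$ such that, for every $s$,
\[
\eps_R(s):=\sup_{(V,D)\ R\text{-admissible}}\bigl\|\P(\,\cdot\mid 0\lr V\off D)-\nu\bigr\|_s\underset{R\to+\infty}{\longrightarrow}0.
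\]}

\noindent Taking $V=\partial\Lambda_R$ and $D=\emptyset$ shows that $\nu$ is the IIC measure. The next proposition is not new.

\begin{prop}\label{prop:A}
Assumption {\rm(A)} holds in cases {\rm(a)}, {\rm(b)} and {\rm(c)}.
\end{prop}

\begin{proof}
In cases (b) and (c), $\P(0\lr x)$ is of order $\|x\|^{2-d}$ and $C$ is a.s.\ finite, see \cite{fh} and \cite{hhs} respectively. Under this two-point estimate, the main theorem of \cite{cchs} states the following. There is a probability measure $\nu$ such that $\P(E\mid0\lr V_n\off D_n)\to\nu(E)$ for every cylinder event $E$ and all sequences of sets $V_n,D_n$ disjoint from $\Lambda_n$, with $V_n$ in the component of the origin in $\Z^d\setminus D_n$. As the sequences are arbitrary, this is (A).

Case (a) goes back to \cite{kesten}. We recall a proof by coupling, see \cite{gps} for arguments of this type. By the Russo--Seymour--Welsh estimates, $C$ is a.s.\ finite, and the probability $\gamma_R$ that $\Lambda_R\setminus\Lambda_s$ contains no open circuit around $\Lambda_s$ tends to $0$. Let $H_1,H_2$ be the connection events associated with two $R$-admissible pairs. We construct configurations $\omega,\omega_1,\omega_2$ with laws $\P$, $\P(\cdot\mid H_1)$ and $\P(\cdot\mid H_2)$.

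First sample independently their restrictions to the edges not contained in $\Lambda_R$. Then reveal edges of $\Lambda_R$ one at a time, with a common uniform variable for the three configurations. Since $H_i$ is increasing, the conditional probability that the next edge is open in $\omega_i$ is at least $p$. So we can ensure that a revealed edge which is open in $\omega$ is open in $\omega_1$ and $\omega_2$. We reveal exactly the edges bordering the faces which can be reached from the outer face of $\Lambda_R$ by crossing edges closed in $\omega$.

With probability at least $1-\gamma_R$, this exploration produces a circuit $\Gamma$ around $\Lambda_s$ which is open in $\omega$, hence in $\omega_1$ and $\omega_2$, and whose interior is not revealed. When $\Gamma$ is open, $H_i$ is the intersection of $\{0\lr\Gamma\}$ with an event which does not involve the interior of $\Gamma$. Thus the interior has the same conditional law $\P(\cdot\mid0\lr\Gamma)$ in $\omega_1$ and $\omega_2$. We get $\|\P(\cdot\mid H_1)-\P(\cdot\mid H_2)\|_s\le\gamma_R$, and (A) follows by Cauchy's criterion.
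\end{proof}

We need to extend (A) to two targets. When $(V_1,D)$ and $(V_2,D)$ are $R$-admissible, we set
\[
H(V_1,V_2,D)=\{0\lr V_1\cup V_2\off D\}\cap\{V_1\lr V_2\off D\}.
\]
For $V_1=V_2$ this is the event considered in (A).

\begin{lem}\label{lem:two}
Assume {\rm(A)}. For every $s$,
\[
\eps'_R(s):=\sup\bigl\|\P(\,\cdot\mid H(V_1,V_2,D))-\nu\bigr\|_s\underset{R\to+\infty}{\longrightarrow}0,
\]
where the supremum is over all $R$-admissible pairs $(V_1,D)$ and $(V_2,D)$.
\end{lem}

\begin{proof}
Write $H=H(V_1,V_2,D)$. All the connections in this proof are off $D$. Fix $r>s+L$, take $R>r$, and let $G$ be the event that $V_1$ and $V_2$ are connected by an open path which also avoids $\Lambda_r$.

We first consider $H\cap G$. Let $W$ be the set of vertices connected to $V_1\cup V_2$ by an open path avoiding $D\cup\Lambda_r$. It is a.s.\ finite. Condition on $W$ and on the states of the edges touching $W$. This determines $G$, and the other edges remain independent with parameter $p$. Let $V'$ be the set of vertices of $\Lambda_r$ joined to $W$ by an open edge. On $G$, the event $H$ coincides with $\{0\lr V'\off D\cup W\}$. If $V'$ is not empty, the pair $(V',D\cup W)$ is $(r-L)$-admissible. Averaging over the conditioning, we get
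\begin{equation}\label{eq:HG}
\|\P(\,\cdot\mid H\cap G)-\nu\|_s\le\eps_{r-L}(s)
\end{equation}
whenever $\P(H\cap G)>0$.

We now show that $G$ is likely given $H$. Set $\pi_i=\P(0\lr V_i)>0$. On $H\setminus G$, a self-avoiding open path from $V_1$ to $V_2$ visits $\Lambda_r$. So $V_1$ and $V_2$ are connected to $\Lambda_r$ by edge-disjoint paths. The BK and Harris inequalities give
\begin{equation}\label{eq:BK}
\P(H\setminus G)\le\P(V_1\lr\Lambda_r)\,\P(V_2\lr\Lambda_r)\le c_r^{-2}\pi_1\pi_2 .
\end{equation}
Fix $\ell>L$, and let $\eta$ range over the atoms of $\cf_\ell$. By the Harris inequality applied conditionally on $\eta$,
\begin{align*}
\P(H)\ge\P(0\lr V_1,\,0\lr V_2)
&\ge\sum_\eta\P(\eta)\,\P(0\lr V_1\mid\eta)\,\P(0\lr V_2\mid\eta)\\
&=\pi_1\pi_2\sum_\eta\frac{\P(\eta\mid0\lr V_1)\,\P(\eta\mid0\lr V_2)}{\P(\eta)}\cdot
\end{align*}
By (A), the last sum converges to $\sum_\eta\nu(\eta)^2/\P(\eta)$ as $R$ goes to infinity, uniformly in $V_1,V_2,D$. Let $I_\ell\in\cf_\ell$ be the event that the origin is connected inside $\Lambda_\ell$ to a vertex outside $\Lambda_{\ell-L}$. We have $\nu(I_\ell)=1$, so the Cauchy--Schwarz inequality yields $\sum_\eta\nu(\eta)^2/\P(\eta)\ge1/\P(I_\ell)$. Together with \eqref{eq:BK}, this gives
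\[
\limsup_{R\to+\infty}\ \sup\ \P(G^c\mid H)\le c_r^{-2}\,\P(I_\ell).
\]
The right-hand side tends to $0$ as $\ell$ grows, because $C$ is a.s.\ finite. We deduce from \eqref{eq:HG} that $\limsup_R\eps'_R(s)\le\eps_{r-L}(s)$, and we let $r$ go to infinity.
\end{proof}

\section{Main result}
\label{sec:main}

Let $(\psi_n)$ be a sequence of positive, translation invariant functions of animals, such that $\E[\psi_n(C)]$ is finite. We consider the tilted probability measures
\[
\mu_n(E)=\frac{\E[\psi_n(C)\ind_E]}{\E[\psi_n(C)]}\cdot
\]

\begin{theo}\label{theo:main}
Assume {\rm(A)}. Suppose that there is a sequence $\lambda_n\to0$ such that, for all animals $K$ and $K'$,
\begin{equation}\label{eq:ratio}
\frac{\psi_n(K)}{\psi_n(K')}\le e^{\lambda_n\rho(K,K')},
\end{equation}
and that for every $k$,
\begin{equation}\label{eq:large}
\lim_{n\to+\infty}\mu_n(|C|\le k)=0.
\end{equation}
Then $\mu_n\to\nu$.
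\end{theo}

\begin{proof}
Fix $s$, $R>s+L$ and $m\ge1$, and write $\Lambda=\Lambda_R$. We call \emph{outer clusters} the open clusters of the lattice deprived of $\Lambda$. Let $\cu$ be the family of the outer clusters which meet $\partial\Lambda$ and have more than $m$ vertices. They are a.s.\ finite, and $\cu$ does not depend on the edges touching $\Lambda$. We set
\[
A=\{\cu\neq\emptyset\text{ and every member of }\cu\text{ is contained in }C\}.
\]

\smallskip
\emph{Step 1: the event $A$ is likely.}
A vertex of $C$ which is in no member of $\cu$ lies either in $\Lambda$, or in an outer cluster which meets $\partial\Lambda$ and has at most $m$ vertices. There are at most $k_0=|\Lambda|+m|\partial\Lambda|$ such vertices. Every edge of $C$ which is in no member of $\cu$ touches one of them. Hence $C$ has at most $k=(1+|\cn|)k_0$ vertices and edges outside the members of $\cu$.

If $A$ fails, then either $|C|\le k_0$, or some member of $\cu$ is disjoint from $C$. Under $\mu_n$ and given $C$, the edges which do not touch $C$ are independent with parameter $p$. Therefore
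\begin{equation}\label{eq:step1}
\mu_n(A^c)\le\mu_n(|C|\le k_0)+|\partial\Lambda|\,t_m .
\end{equation}

\smallskip
\emph{Step 2: removing the weight.}
Let $u$ be a non-empty possible value of $\cu$, and set $B_u=A\cap\{\cu=u\}$. By Step 1, any two values $K,K'$ of $C$ on $B_u$ satisfy $\rho(K,K')\le2k$. We deduce from \eqref{eq:ratio} that for every event $E$,
\begin{equation}\label{eq:step2}
e^{-2k\lambda_n}\,\P(E\mid B_u)\le\mu_n(E\mid B_u)\le e^{2k\lambda_n}\,\P(E\mid B_u).
\end{equation}

\smallskip
\emph{Step 3: $\cu$ has at most two members.}
Let $Q$ be the event that all the edges touching $\Lambda$ are open. It is independent of $\cu$ under $\P$, and $Q\cap\{\cu=u\}\subset B_u$. Thus $\P(Q\mid B_u)\ge c_R$, and $\mu_n(Q\mid B_u)\ge e^{-2k\lambda_n}c_R$ by \eqref{eq:step2}. If $Q$ holds and $\cu$ has at least three members, then the origin is an $(R,m)$-branching vertex of $C$. By \eqref{eq:reroot} and Lemma \ref{lem:branch}, this has $\mu_n$-probability at most $|\Lambda_{2R}|/m$. Summing over $u$, we obtain
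\begin{equation}\label{eq:step3}
\mu_n(A,\ \#\cu\ge3)\le e^{2k\lambda_n}\,\frac{|\Lambda_{2R}|}{c_R\,m}\cdot
\end{equation}

\smallskip
\emph{Step 4: one or two members.}
Let $u=\{U_1,U_2\}$, where possibly $U_1=U_2$, and let $D$ be the set of vertices of $U_1\cup U_2$. We write $B_u=O\cap J\cap N$, where:
\begin{itemize}
\item $O$ is the event that $U_1$ and $U_2$ are outer clusters;
\item $J$ is the event that $U_1$ and $U_2$ are connected to the origin;
\item $N$ is the event that no other outer cluster belongs to $\cu$.
\end{itemize}
The event $O$ depends only on edges which touch $D$ and do not touch $\Lambda$. It follows that $\P(N^c\mid O)\le|\partial\Lambda|\,t_m$ and $\P(J\mid O)\ge\P(Q)=c_R$. Hence
\[
\|\P(\,\cdot\mid B_u)-\P(\,\cdot\mid O\cap J)\|_s\le\P(N^c\mid O\cap J)\le|\partial\Lambda|\,t_m/c_R .
\]
Condition on $O$ and on the states of the edges between $D$ and $\Lambda$. This fixes all the edges touching $D$, and no other. Let $V_i$ be the set of vertices of $\Lambda$ joined to $U_i$ by an open edge. An open path can enter or leave $U_i$ only through $V_i$. So $J$ fails if $V_1$ or $V_2$ is empty, and otherwise $J$ coincides with $H(V_1,V_2,D)$. In the latter case, $(V_1,D)$ and $(V_2,D)$ are $(R-L)$-admissible. Lemma \ref{lem:two} and an average over the conditioning give
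\begin{equation}\label{eq:step4}
\|\P(\,\cdot\mid B_u)-\nu\|_s\le\eps'_{R-L}(s)+|\partial\Lambda|\,t_m/c_R .
\end{equation}

\smallskip
\emph{Conclusion.}
We decompose $\mu_n$ according to $A^c$ and the events $B_u$. Using \eqref{eq:large} and \eqref{eq:step1}--\eqref{eq:step4}, we get
\[
\limsup_{n\to+\infty}\|\mu_n-\nu\|_s\le|\partial\Lambda_R|\,t_m\Bigl(1+\frac1{c_R}\Bigr)+\frac{|\Lambda_{2R}|}{c_R\,m}+\eps'_{R-L}(s).
\]
Let $m$ go to infinity, and then $R$.
\end{proof}

\section{Local statistics of a large cluster}
\label{sec:LD}

The indicator of $\{|C|=n\}$ does not satisfy \eqref{eq:ratio}. We apply Theorem \ref{theo:main} instead to a slowly varying weight built from the event that we want to exclude.

\begin{theo}\label{theo:LD}
Assume {\rm(A)}. For every local function $F$ and every $\eps>0$, there exists $c>0$ such that, for $n$ large enough,
\[
\P\bigl(|C|=n,\ |\overline F-\nu(F)|>\eps\bigr)\le e^{-cn}.
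\]
\end{theo}

\begin{proof}
We may suppose that $F$ is $\cf_s$-measurable with values in $[0,1]$. For an animal $K$ containing the origin, set $f(K)=\E[F\mid C=K]$. Given $C=K$, the edges of $K$ are open, the other edges touching $K$ are closed, and the remaining ones are independent with parameter $p$. Thus $f(K)$ depends only on the vertices and edges of $K$ contained in $\Lambda_s$. For any animal $K$, we define
\[
X(K)=\sum_{x\in K}f(K-x).
\]
This function is translation invariant. A vertex or an edge affects at most $|\Lambda_s|$ terms of the sum, so
\begin{equation}\label{eq:lip}
|X(K)-X(K')|\le|\Lambda_s|\,\rho(K,K').
\end{equation}
We also have $\E[\overline F\mid C]=X(C)/|C|$.

Given a value of $C$ with $n$ vertices, $n\overline F$ is a function of at most $|\cn||\Lambda_s|n$ independent edges, each of which changes it by at most $|\Lambda_s|$. By the bounded differences inequality \cite{mcd}, the conditional probability that $|n\overline F-X(C)|>\eps n/2$ is at most $2e^{-c'n}$, where $c'>0$ depends neither on $n$ nor on the value of $C$. Set $a=\nu(F)+\eps/2$. Since we can replace $F$ by $1-F$, it remains to prove that
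\[
\limsup_{n\to+\infty}\frac1n\log\P\bigl(|C|=n,\ X(C)\ge an\bigr)<0.
\]

Suppose that this fails. Then, along a subsequence to which we restrict ourselves, there are $\delta_n\to0$ such that
\begin{equation}\label{eq:contra}
\P\bigl(|C|=n,\ X(C)\ge an\bigr)\ge e^{-\delta_n^2n}.
\end{equation}
Increasing $\delta_n$ if necessary, we may assume that $\delta_n^2n\to+\infty$. We set
\[
\Delta_n(K)=\bigl||K|-n\bigr|+\bigl(an-X(K)\bigr)_+
\quad\text{and}\quad
\psi_n(K)=e^{-\delta_n\Delta_n(K)}.
\]
By \eqref{eq:lip}, Condition \eqref{eq:ratio} holds with $\lambda_n=(1+|\Lambda_s|)\delta_n$. As $\psi_n(C)=1$ on the event in \eqref{eq:contra}, we have $\E[\psi_n(C)]\ge e^{-\delta_n^2n}$. Therefore
\[
\mu_n\bigl(\Delta_n(C)>2\delta_nn\bigr)\le e^{-2\delta_n^2n}\,e^{\delta_n^2n}\underset{n\to+\infty}{\longrightarrow}0.
\]
So, with $\mu_n$-probability tending to $1$,
\[
\bigl||C|-n\bigr|\le2\delta_nn\quad\text{and}\quad X(C)\ge(a-2\delta_n)n.
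\]
In particular \eqref{eq:large} holds, and Theorem \ref{theo:main} gives $\mu_n(F)\to\nu(F)$. On the other hand, by \eqref{eq:reroot} and because the weight depends only on $C$,
\[
\mu_n(F)=\mu_n(\overline F)=\mu_n\bigl(X(C)/|C|\bigr).
\]
Since $X\ge0$, the lower limit of the right-hand side is at least $a>\nu(F)$. This is a contradiction.
\end{proof}

\section{Examples}
\label{sec:ex}

We assume (A) throughout this section. By Proposition \ref{prop:A}, the statements are unconditional in cases (a), (b) and (c).

\subsection{Conditioning on the volume}
\label{sec:volume}

\begin{theo}\label{theo:volume}
Let $(q_n)$ be a sequence in $(0,1)$ which converges to the critical parameter $p$. Then
\[
\P_{q_n}\bigl(\,\cdot\bigm||C|=n\bigr)\underset{n\to+\infty}{\longrightarrow}\nu .
\]
Moreover, for every local function $F$ and every $\eps>0$, there exists $c>0$ such that, for $n$ large enough,
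\begin{equation}\label{eq:quenched}
\P_{q_n}\bigl(|\overline F-\nu(F)|>\eps\bigm||C|=n\bigr)\le e^{-cn}.
\end{equation}
\end{theo}

\begin{proof}
Let $F$ be $\cf_s$-measurable. The events $\{|C|=n\}$ and $\{|C|=n,\ |\overline F-\nu(F)|>\eps\}$ are disjoint unions of cylinders, obtained by prescribing $C$ and the states of the edges in the boxes $x+\Lambda_s$, $x\in C$. Each cylinder involves $O(n)$ edges. Its probabilities under $\P_{q_n}$ and $\P$ therefore differ by a factor $e^{o(n)}$, uniformly in the cylinder. So \eqref{eq:quenched} follows from Theorem \ref{theo:LD} and Lemma \ref{lem:subexp}. Finally, \eqref{eq:reroot} with $\psi(K)=\ind_{\{|K|=n\}}$ gives
\[
\E_{q_n}\bigl[F\bigm||C|=n\bigr]=\E_{q_n}\bigl[\,\overline F\bigm||C|=n\bigr],
\]
which tends to $\nu(F)$ by \eqref{eq:quenched}.
\end{proof}

\begin{rem}
The ball of a given radius around the origin, for the graph distance of $C$, is a local function of the configuration. Thus \eqref{eq:quenched} implies that the cluster conditioned on $|C|=n$ converges in probability, in the Benjamini--Schramm sense, to the IIC.
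\end{rem}

\subsection{Conditioning on an event of sub-exponential cost}
\label{sec:subexp}

\begin{prop}\label{prop:subexp}
Let $\ca_n$ be a translation invariant set of animals, all of which have at least $k_n$ vertices. If
\[
\lim_{n\to+\infty}k_n=+\infty\quad\text{and}\quad\lim_{n\to+\infty}\frac1{k_n}\log\P(C\in\ca_n)=0,
\]
then $\P(\,\cdot\mid C\in\ca_n)\to\nu$.
\end{prop}

\begin{proof}
Let $F$ be local and $\eps>0$. Summing the bound of Theorem \ref{theo:LD} over the volumes larger than $k_n$, we get, for $n$ large,
\[
\P\bigl(|\overline F-\nu(F)|>\eps\bigm|C\in\ca_n\bigr)\le\frac{e^{-ck_n}}{(1-e^{-c})\,\P(C\in\ca_n)}\cdot
\]
The right-hand side tends to $0$, and we conclude with \eqref{eq:reroot}.
\end{proof}

By Lemma \ref{lem:subexp}, the proposition applies to $\{|C|\ge n\}$. It also applies to the intersection of $\{|C|=n\}$ with any constraint on the shape of the cluster whose conditional probability is $e^{-o(n)}$. No monotonicity is required.

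\begin{rem}
The condition on the cost cannot be relaxed to an exponential one. The event that $C$ is a segment of $n$ vertices parallel to the first axis has probability at least $e^{-Mn}$ for some constant $M$, and the cluster conditioned on it converges to a line.
\end{rem}

\subsection{Large clusters in a box}
\label{sec:box}

\begin{prop}
For every local function $F$ and every $\eps>0$, there exists $M$ with the following property. Almost surely, for $N$ large enough, every cluster $K$ which meets $\Lambda_N$ and has at least $M\log N$ vertices satisfies
\[
\Bigl|\frac1{|K|}\sum_{x\in K}F\circ\theta_x-\nu(F)\Bigr|\le\eps .
\]
\end{prop}

\begin{proof}
By Theorem \ref{theo:LD} and a union bound over the vertices of $\Lambda_N$, the property fails for a given large $N$ with probability at most $|\Lambda_N|N^{-cM}/(1-e^{-c})$. This is summable when $cM>d+1$, and we apply the Borel--Cantelli lemma.
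\end{proof}

\section{Lattice animals at the percolation point}
\label{sec:animals}

For a real $\alpha$ and for $\beta<0$, we consider the free energy
\[
\Phi(\alpha,\beta)=\lim_{n\to+\infty}\frac1n\log\sum_{K\ni0,\ |K|=n}e^{\alpha e(K)+\beta b(K)}.
\]
The limit exists by the concatenation used for Lemma \ref{lem:subexp}, and it is finite since the number of animals grows exponentially. This is a standard model for the collapse of branched polymers. The point $(\alpha_c,\beta_c)=(\log p,\log(1-p))$ is expected to lie on the line of the collapse transition, see {\sc Hsu} and {\sc Grassberger} \cite{hg}. The next result rules out a first order transition at this point. We denote by $2\bar e$ the expected number of open edges at the origin under $\nu$, and we set $\bar b=\bar e(1-p)/p$.

\begin{cor}
Assume {\rm(A)}. Then $\Phi(\alpha_c,\beta_c)=0$, and $\Phi$ is differentiable at $(\alpha_c,\beta_c)$ with gradient $(\bar e,\bar b)$.
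\end{cor}

\begin{proof}
The first assertion is Lemma \ref{lem:subexp}. If $F$ is half the number of open edges at the origin, then $\overline F=e(C)/|C|$. So Theorem \ref{theo:LD} controls $e(C)$. For the perimeter we argue as in \cite{akn}. Revealing one by one the edges touching $C$ produces independent Bernoulli variables with parameter $p$. On $\{|C|=n\}$ this stops after $e(C)+b(C)\le|\cn|n$ steps, of which $e(C)$ are successes. By Hoeffding's inequality, for every $\eta>0$, the event $\{|C|=n,\ |(1-p)e(C)-p\,b(C)|>\eta n\}$ has exponentially small probability. Altogether, for every $\eps>0$ there is $c>0$ such that, for $n$ large,
\[
\P\bigl(|C|=n,\ |e(C)-\bar en|+|b(C)-\bar bn|>\eps n\bigr)\le e^{-cn}.
\]
Let $h=|\alpha|+|\beta|$ be small. We have
\[
\Phi(\alpha_c+\alpha,\beta_c+\beta)=\lim_{n\to+\infty}\frac1n\log\E\bigl[e^{\alpha e(C)+\beta b(C)}\ind_{\{|C|=n\}}\bigr].
\]
Splitting the expectation according to the event above and using Lemma \ref{lem:subexp}, we obtain
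\[
\alpha\bar e+\beta\bar b-\eps h\le\Phi(\alpha_c+\alpha,\beta_c+\beta)\le\max\bigl(\alpha\bar e+\beta\bar b+\eps h,\ |\cn|h-c\bigr).
\]
For $h$ small enough, the maximum equals its first term. As $\eps$ is arbitrary, this proves the differentiability.
\end{proof}

\end{document}
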